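\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Prob}{\operatorname{Prob}}
\newcommand{\Ktop}{K^{\mathrm{top}}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{noname}[lemma]{}

\begin{document}

\title[Crossed products of free Cantor systems]{Representing Kirchberg algebras as crossed products of free Cantor systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every Kirchberg algebra satisfying the UCT is the crossed product of a free, minimal, amenable action of a discrete group on the Cantor set (minus a point, if the algebra has no unit). One finitely presented group serves for all of them. In particular, all these algebras have principal ample groupoid models. We also determine which of them arise in this way from each free group, and which free products give rise to $\Oo_\infty$.
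\end{abstract}
\maketitle

\section{Introduction}

A Kirchberg algebra is a separable, nuclear, simple, purely infinite $C^*$-algebra. By the theorem of Kirchberg and Phillips \cite{Phil,Ror}, those satisfying the UCT are classified by their $K$-groups and, in the unital case, the class of the unit. Thus, any construction whose $K$-theory can be controlled provides models for these algebras, and one may ask how simple the dynamics behind such a model can be.

Spielberg \cite{Sp} and Katsura \cite{Kat} obtained models from graph-like objects. Exel and Pardo \cite{EP} described Katsura's algebras $\Oo_{A,B}$ as crossed products of totally disconnected spaces by inverse semigroups. Their final theorem realizes every pair of finitely generated abelian groups as the $K$-theory of a unital Kirchberg algebra coming from a minimal, essentially principal, locally contracting ample groupoid. Their simplicity criterion has since been completed by Aakre and Szak\'acs \cite{AS}, and ample groupoid models are known for all UCT Kirchberg algebras \cite{CFH}. Later work has sought to improve on such models in two directions.\vspace{.2truecm}

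The first is to remove the isotropy. Principal ample models were found for particular families, among them the Cuntz algebras $\Oo_n$ with $n<\infty$ \cite{BCSS,SW,ES1}. Recently Evington and Sibbel \cite{ES2,ES3}, and independently Oyetunbi and Yang \cite{OY}, obtained principal \'etale models for all UCT Kirchberg algebras. These theorems provide unit spaces of finite dimension, rather than of dimension zero.

The second is to replace the inverse semigroup by a group. Schafhauser, Tikuisis and White ask which classifiable $C^*$-algebras have the form $C(X)\rtimes_r\Gamma$ \cite[Problem XLV]{STW}. R\o rdam and Sierakowski \cite{RS} showed that every countable exact nonamenable group has a free Cantor system whose crossed product is some Kirchberg algebra. Elliott and Sierakowski \cite{ElS} and Suzuki \cite{Suz} computed the $K$-theory of families of examples for free groups. Wu \cite{Wu} realized the stable UCT Kirchberg algebras as crossed products, with a group depending on the algebra. For the unital ones, Buss and Kranz \cite{BK} used partial actions, and they leave open whether the examples known to come from global actions exhaust the class \cite[Remark 7.7]{BK}. Finally, Curda, Hua and Slutsky \cite{CHS} obtained $\Oo_\infty$ from topologically free actions of acyclic hyperbolic groups on the Hilbert cube.\vspace{.2truecm}

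In this paper we will reach both goals at once, in dimension zero. We show that \emph{there is a finitely presented group $\Gamma$ such that every UCT Kirchberg algebra is isomorphic to $C_0(X)\rtimes\Gamma$ for a free, minimal, amenable action of $\Gamma$ on the Cantor set, or on the Cantor set minus a point} (Corollary \ref{Cor:Higman}). This settles the purely infinite case of the problem quoted above, and gives each of these algebras a $C^*$-diagonal with totally disconnected spectrum. More precisely, a countable nontrivial free product containing $\F_2\times\F_2$ has this universal property if and only if it is exact, torsion-free, and its classifying space has the $K$-homology of a point (Theorem \ref{Thm:Main}). We also show that a unital UCT Kirchberg algebra arises from the free group $\F_n$ if and only if its $K_1$-group is free of rank at least $n$ (Theorem \ref{Thm:FreeGroups}).

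Our method is to blow up orbits, in the manner of Denjoy. Cantor minimal systems were already used to remove isotropy in \cite{SW,ES1}, and doing so usually changes the $K$-theory. We insert them along one orbit at a time. Each step creates unwanted classes in $K_0$, but a step performed at an attracting fixed point can also kill any one class created earlier. After infinitely many steps both the isotropy and the unwanted classes have disappeared. The use of acyclic groups, and of actions on spaces of probability measures, follows \cite{CHS}. The use of products to obtain torsion in $K_1$ follows \cite{Sp}.\vspace{.2truecm}

The paper is arranged as follows. Section 2 fixes notation and lists the results that we quote. In Section 3 we blow up a single orbit, and in Section 4 we iterate this to obtain free actions with prescribed homology. Section 5 gives every exact torsion-free group a free amenable action whose module of functions is as simple as possible. In Section 6 we assemble these actions into minimal actions of free products. Section 7 deals with free groups, and Section 8 contains the main theorem.

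\section{Summary on Kirchberg algebras and crossed products}

In this section we will set up our notation and state the known results to be used later. All groups are countable and discrete. We write $\Z^{(r)}$ for the free abelian group of rank $r\in\{0,1,\dots,\infty\}$.

\begin{noname}\label{Notation}
A \emph{$\Gamma$-space} is a second countable, locally compact, totally disconnected Hausdorff space $X$ with an action of $\Gamma$. We set
$$M(X):=C_c(X,\Z),\qquad H_k(\Gamma,X):=H_k(\Gamma;M(X)),\qquad H_k(\Gamma):=H_k(\Gamma;\Z).$$
The group $M(X)$ is free abelian. We have $K_0(C_0(X))=M(X)$ and $K_1(C_0(X))=0$. If $U\subseteq X$ is compact and open, $[U]$ denotes the class of $1_U$ in $H_0(\Gamma,X)$.

An \emph{extension} is a proper continuous equivariant surjection $\pi:Y\to X$. It gives an inclusion $M(X)\subseteq M(Y)$, and so maps $\pi^*$ in homology. It is \emph{irreducible} if each nonempty open subset of $Y$ contains $\pi^{-1}(N)$ for some nonempty open $N\subseteq X$. Irreducible extensions are closed under composition and under inverse limits of sequences. They preserve minimality and the absence of isolated points.
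\end{noname}

\begin{definition}\label{Def:Represents}
A group $\Gamma$ \emph{represents} a $C^*$-algebra $A$ if $A\cong C_0(X)\rtimes_r\Gamma$ for some $\Gamma$-space $X$ without isolated points on which the action is free, minimal and amenable.
\end{definition}

Such an $X$ is the Cantor set if $A$ is unital, and the Cantor set minus a point otherwise.

\begin{noname}\label{Facts}
We will use the following facts.
\begin{enumerate}
\item Unital UCT Kirchberg algebras are classified by $(K_0,[1],K_1)$. The nonunital ones are stable, and are classified by $(K_0,K_1)$ \cite{Phil,Ror}.
\item An action on a compact space $X$ is amenable if there are continuous maps $m_n:X\to\Prob(\Gamma)$ with $\sup_x\|m_n(\gamma x)-\gamma m_n(x)\|_1\to0$ for all $\gamma$. For the locally compact case see \cite{AD2}. Amenability is equivalent to nuclearity of the reduced crossed product, which then equals the full one. It passes from $X$ to any space with a continuous equivariant map to $X$. A group is exact if and only if it acts amenably on some compact metrizable space \cite{AD2,BO}.
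\item Suppose that each nonempty open subset of a $\Gamma$-space $X$ contains a compact open set $U$ with $\gamma U\subsetneq U$ for some $\gamma$; we then call $X$ \emph{locally contracting}. If moreover the action is free, minimal and amenable, then $C_0(X)\rtimes\Gamma$ is a UCT Kirchberg algebra. Indeed, it is simple \cite{ArS}, purely infinite \cite[Proposition 2.4]{AD1}, and satisfies the UCT \cite{Tu}.
\item If $\Lambda\le\Gamma$ and $X$ is a $\Lambda$-space, the induced space $\Gamma\times_\Lambda X$ has the same homology as $X$, by Shapiro's lemma. Its crossed product is $(C_0(X)\rtimes_r\Lambda)\otimes\mathcal K(\ell^2(\Gamma/\Lambda))$, by Green's theorem. Hence, if $\Lambda$ represents $A$, then $\Gamma$ represents $A\otimes\mathcal K(\ell^2(\Gamma/\Lambda))$.
\item If $\Gamma=\F_n$ with $n\le\infty$, then $K_i(C_0(X)\rtimes_r\Gamma)\cong H_i(\Gamma,X)$ for $i=0,1$, with $[1_U]$ corresponding to $[U]$ \cite{PV}.
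\item Let $\Gamma$ act on a countable tree $T$, with compactification $\overline T$ as in (\ref{Tree}), and on a compact space $X$. If every vertex stabilizer acts amenably on $X$, then $\Gamma$ acts amenably on $\overline T\times X$. Amalgamated free products of exact groups are exact. See \cite[Section 5.2]{BO}.
\end{enumerate}
\end{noname}

\begin{noname}\label{Spectral}
Let $\Gamma$ be torsion-free, and let $D$ be a separable $\Gamma$-$C^*$-algebra. The skeleta of $E\Gamma$ give a convergent spectral sequence
$$E^2_{p,q}=H_p(\Gamma;K_q(D))\ \Longrightarrow\ \Ktop_{p+q}(\Gamma;D),$$
natural for $KK^\Gamma$-morphisms (see \cite{Kas}, and \cite{PY} for ample groupoids). For $D=\C$ it is the Atiyah--Hirzebruch spectral sequence of $K_*(B\Gamma)$, the $K$-homology of $B\Gamma$ with compact supports. If $D=C(X)$ and the action is amenable, the assembly map $\Ktop_*(\Gamma;D)\to K_*(D\rtimes\Gamma)$ is an isomorphism \cite{Tu,CEO}. The resulting edge map $H_0(\Gamma;K_0(D))\to K_0(D\rtimes\Gamma)$ is induced by the inclusion of $D$.
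\end{noname}

\section{Blowing up an orbit}

In this section we will replace each point of one orbit by a compact space, and compute the effect on the module $M(X)$.

\begin{definition}\label{Def:Datum}
Let $X$ be a $\Gamma$-space without isolated points, let $p\in X$ have stabilizer $\Gamma_p$, and let $L$ be a nonempty compact $\Gamma_p$-space. A \emph{blow-up datum} consists of a compact open neighborhood $V$ of $p$ and a continuous map $\phi:V\setminus\{p\}\to L$ such that:
\begin{enumerate}
\item[(a)] For each $h\in\Gamma_p$, we have $\phi(hx)=h\phi(x)$ for all $x\ne p$ close enough to $p$.
\item[(b)] $\phi(N\setminus\{p\})=L$ for every neighborhood $N\subseteq V$ of $p$.
\end{enumerate}
We write $\overline M(L):=M(L)/\Z1$, and $\bar f$ for the class of $f\in M(L)$.
\end{definition}

\begin{proposition}\label{Prop:BlowUp}
Given a blow-up datum, there is an irreducible extension $\pi:X'\to X$ such that:
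\begin{enumerate}
\item Points outside $\Gamma p$ have a single preimage, and $\pi^{-1}(p)\cong L$ as $\Gamma_p$-spaces.
\item There is an exact sequence of $\Z\Gamma$-modules
$$0\longrightarrow M(X)\longrightarrow M(X')\overset{\sigma}{\longrightarrow}\Z\Gamma\otimes_{\Z\Gamma_p}\overline M(L)\longrightarrow0.$$
\item The set $X'\setminus\pi^{-1}(\Gamma p)$ is dense, and $\phi\circ\pi$ extends to a continuous map $\hat\phi:\pi^{-1}(V)\to L$. For $f\in M(L)$, the function $\hat f:=f\circ\hat\phi$, extended by zero, satisfies $\sigma(\hat f)=1\otimes\bar f$.
\end{enumerate}
\end{proposition}

\begin{proof}
The set $X^\circ:=X\setminus\Gamma p$ is dense, by Baire's theorem. Let $\mathcal R$ be the ring of locally constant functions $u:X^\circ\to\Z$ which vanish outside a compact subset of $X$ and have the following property: for each $\gamma\in\Gamma$ there is $u_\gamma\in M(L)$ with
$$u(\gamma y)=u_\gamma(\phi(y))\quad\text{for all }y\in X^\circ\text{ close enough to }p.$$
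By (b) and the density of $X^\circ$, the function $u_\gamma$ is unique. By (a), $u_{\gamma h}=h^{-1}u_\gamma$ for $h\in\Gamma_p$. The ring $\mathcal R$ is $\Gamma$-invariant and contains $M(X)$. It also contains, for each $f\in M(L)$, the function $\hat f$ equal to $f\circ\phi$ on $V\cap X^\circ$ and to zero elsewhere.

Let $u\in\mathcal R$. Every $x\in X$ has an open neighborhood $N$ on which $u$ takes finitely many values and agrees with a locally constant function on $N\setminus\{x\}$. By compactness, $u$ has finite range, and $u_\gamma$ is constant for all but finitely many cosets $\gamma\Gamma_p$. So we may define
$$\sigma(u):=\sum_{\gamma\Gamma_p\in\Gamma/\Gamma_p}\gamma\otimes\overline{u_\gamma}.$$
This map is equivariant, and it is onto because $\sigma(\hat f)=1\otimes\bar f$. Its kernel consists of the functions having a locally constant extension to $X$, so it equals $M(X)$. In particular, $\mathcal R$ is countable.

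The indicator functions of the nonzero level sets of $u$ belong to $\mathcal R$, so $\mathcal R$ is spanned by idempotents. By Stone duality, $\mathcal R=M(X')$ for a $\Gamma$-space $X'$, in which the evaluations at points of $X^\circ$ are dense. Each idempotent of $\mathcal R$ lies under one of $M(X)$, so the inclusion $M(X)\subseteq\mathcal R$ is dual to an extension $\pi:X'\to X$. Each nonzero idempotent of $\mathcal R$ lies over a nonzero one of $M(X)$, so $\pi$ is irreducible. This proves (2).

The ring $M(\pi^{-1}(x))$ is the quotient of $\mathcal R$ by the functions vanishing near $x$. It is $\Z$ if $x\in X^\circ$. For $x=p$, the map $u\mapsto u_1$ identifies it equivariantly with $M(L)$. This proves (1). Finally, $\hat\phi$ is the map dual to the unital ring homomorphism $M(L)\to1_V\mathcal R$, $f\mapsto\hat f$, and (3) follows.
\end{proof}

\section{Attracting points and free extensions}

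In this section we will see that blowing up attracting points removes their isotropy and, at the same time, lets us prescribe $H_0$.

\begin{noname}\label{Sturmian}
Fix an irrational $\theta\in(0,1)$. The Sturmian system $(S,\tau)$ is the Cantor set $S$ for which $M(S)$ is the ring of right-continuous, integer-valued step functions on $\mathbb R/\Z$ with jumps in $\Z\theta$. The homeomorphism $\tau$ is induced by the rotation by $\theta$. It factors onto this rotation, so it has no periodic points.

Recording the jumps maps $M(S)$ onto the augmentation ideal of $\Z[\tau^{\pm1}]$, with kernel $\Z1$. Hence, if $\chi:=1_{[0,\theta)}$, then $\{1\}\cup\{\chi\circ\tau^n\mid n\in\Z\}$ is a $\Z$-basis of $M(S)$.
\end{noname}

\begin{definition}\label{Def:Attracting}
A point $p$ of a $\Gamma$-space is \emph{attracting} if $\Gamma_p$ is infinite cyclic and there are a generator $g$ of $\Gamma_p$ and a compact open set $V$ with $gV\subsetneq V$ and $\bigcap_{n\ge0}g^nV=\{p\}$.

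A $\Gamma$-space is \emph{admissible} if it is minimal, every point with nontrivial stabilizer is attracting, and there are infinitely many orbits of such points.
\end{definition}

Put $D:=V\setminus gV$. The sets $g^nV$ form a neighborhood base at $p$, and $V\setminus\{p\}=\bigsqcup_{n\ge0}g^nD$. Since $p$ is isolated among the fixed points of $g$, a $\Gamma$-space has only countably many attracting points. If $p$ has a single preimage in an extension, then this preimage is again attracting.

\begin{lemma}\label{Lem:Comparison}
Let $X$ be minimal, with an attracting point $p$, and let $D$ be as above. Then:
\begin{enumerate}
\item $X$ has no isolated points, and every irreducible extension of $X$ is locally contracting.
\item Every element of $H_0(\Gamma,X)$ equals $[U]$ for a compact open set $U$ with $\emptyset\ne U\subsetneq D$.
\end{enumerate}
\end{lemma}

\begin{proof}
The point $p$ is not isolated, so by minimality no point is. Any nonempty open set $O$ meets $\Gamma p$, and so contains a set $\gamma g^mV$. The element $\gamma g\gamma^{-1}$ maps this set properly into itself, and does the same to its preimage in any extension. This proves (1).

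The set $O$ contains the pairwise disjoint sets $\gamma g^nD$, $n\ge m$. By minimality, any compact open set $C$ can be cut into finitely many compact open pieces, each with a translate inside $D$. Moving the pieces into different sets $\gamma g^nD$, we get a compact open set $C'\subseteq O$ with $[C']=[C]$, nonempty if $C$ is.

Now $[D]=[V]-[gV]=0$. Taking $O=D$, we get $-[C]=[D\setminus C']$. Thus, every class has the form $[C_1]+\dots+[C_k]$, and we may take $C_1=D$. To obtain $U$, move the sets $C_i$ into pairwise disjoint nonempty open subsets of $D$ which do not cover $D$.
\end{proof}

\begin{lemma}\label{Lem:Step}
Let $X$ be minimal, let $p\in X$ be attracting, and let $\xi\in H_0(\Gamma,X)$. There are irreducible extensions $X'$ and $X''$ of $X$ which are one-to-one over $X\setminus\Gamma p$, have trivial stabilizers over $\Gamma p$, and satisfy:
\begin{enumerate}
\item $H_k(\Gamma,X)\to H_k(\Gamma,X')$ is bijective for $k\ge1$. For $k=0$ it is injective with cokernel $\Z$.
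\item $H_k(\Gamma,X)\to H_k(\Gamma,X'')$ is bijective for $k\ge2$, and there is an exact sequence
$$0\to H_1(\Gamma,X)\to H_1(\Gamma,X'')\to\Z\overset{\xi}{\longrightarrow}H_0(\Gamma,X)\to H_0(\Gamma,X'')\to\Z^3\to0.$$
\end{enumerate}
\end{lemma}

\begin{proof}
Let $L$ be $S$ or $S\times\{0,1\}$, with $g$ acting by $\tau$ on each copy of $S$. This action of $\Gamma_p$ is free. Any homeomorphism $\phi:D\to L$ between these Cantor sets extends to a blow-up datum by $\phi(g^nx):=g^n\phi(x)$, $n\ge0$. We apply Proposition \ref{Prop:BlowUp} and take the long exact homology sequence.

(1) Take $L=S$. By (\ref{Sturmian}), $\overline M(L)\cong\Z\Gamma_p$, so $M(X')/M(X)\cong\Z\Gamma$.

(2) Take $L=S\times\{0,1\}$. Write $\xi=[U]$ as in Lemma \ref{Lem:Comparison}, and choose $\phi$ with $\phi(U)=S\times\{1\}$. Let $e$ be the indicator function of $S\times\{1\}$. Then $\overline M(L)\cong\Z\bar e\oplus(\Z\Gamma_p)^2$, with $\bar e$ invariant. By Shapiro's lemma, $M(X'')/M(X)$ has homology $\Z^3$ in degree $0$, $\Z$ in degree $1$, and zero in higher degrees. The generator in degree $1$ is the cycle $[g]\otimes\bar e$, which lifts to the chain $[g]\otimes\hat e$. Off the blown-up orbit, $\hat e$ is the indicator function of $\bigcup_{n\ge0}g^nU$. Hence $\hat e-g\hat e=1_U$, and the connecting map sends the generator to $\pm\xi$.
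\end{proof}

We can now prove the main result of this section.

\begin{theorem}\label{Thm:Surgery}
Let $X$ be an admissible $\Gamma$-space such that $H_0(\Gamma,X)$ is free abelian. Let $G$ be a countable abelian group, let $\mu:H_0(\Gamma,X)\to G$ be a homomorphism, and let $0\le r\le\infty$. Then there is an irreducible extension $\pi:Y\to X$ such that:
\begin{enumerate}
\item The action on $Y$ is free, minimal and locally contracting.
\item There is an isomorphism $H_0(\Gamma,Y)\cong G$ carrying $\pi^*$ to $\mu$.
\item $H_1(\Gamma,Y)\cong H_1(\Gamma,X)\oplus\Z^{(r)}$.
\item $\pi^*:H_k(\Gamma,X)\to H_k(\Gamma,Y)$ is bijective for $k\ge2$.
\end{enumerate}
If $X$ is amenable, then so is $Y$, and $C_0(Y)\rtimes\Gamma$ is a UCT Kirchberg algebra.
\end{theorem}

\begin{proof}
Put $P_m:=H_0(\Gamma,X)\oplus\Z e_1\oplus\dots\oplus\Z e_m$ and $P:=\bigcup_mP_m$. Extend $\mu$ to a surjection $P\to G$. Its kernel $R$ is free abelian, since $P$ is. Choose a finite or infinite sequence $\rho_1,\rho_2,\dots$ consisting of a basis of $R$ together with $r$ terms equal to zero. Let $p_1,p_2,\dots$ represent the orbits of attracting points of $X$.

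We will construct irreducible extensions $X=X_0\leftarrow X_1\leftarrow\cdots$, integers $m_n\ge n$ and $k_n\ge0$, and compatible surjections $q_n:P_{m_n}\to H_0(\Gamma,X_n)$ such that:
\begin{enumerate}
\item[(i)] $X_n\to X$ is one-to-one outside the orbits of $p_1,\dots,p_n$, and stabilizers over these orbits are trivial.
\item[(ii)] $\ker q_n$ is generated by $\rho_1,\dots,\rho_{k_n}$.
\end{enumerate}
Start with $m_0=k_0=0$ and $q_0=\mathrm{id}$. Given $X_n$, the point $p_{n+1}$ has a single preimage in $X_n$, which is attracting. We apply Lemma \ref{Lem:Step} at this point, distinguishing two cases.\vspace{.1truecm}

\emph{Case 1: $\rho_{k_n+1}$ exists and lies in $P_{m_n}$.} Take $\xi:=q_n(\rho_{k_n+1})$ and $X_{n+1}:=X_n''$. Put $m_{n+1}:=m_n+3$ and $k_{n+1}:=k_n+1$. Define $q_{n+1}$ by sending the three new generators to lifts of a basis of $\Z^3$. The exact sequence shows that $q_{n+1}$ is onto and satisfies (ii). If $\rho_{k_n+1}\ne0$, then $\xi$ has infinite order, because the nonzero $\rho_k$ are linearly independent. In that case $H_1$ does not change. If $\rho_{k_n+1}=0$, then $H_1$ acquires a direct summand $\Z$.

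\emph{Case 2: otherwise.} Take $X_{n+1}:=X_n'$, $m_{n+1}:=m_n+1$ and $k_{n+1}:=k_n$. Send the new generator to a lift of a generator of the cokernel $\Z$. Again $q_{n+1}$ is onto and satisfies (ii), and $H_1$ does not change.\vspace{.1truecm}

Since $m_n\to\infty$, every $\rho_k$ is used at some step. Let $Y:=\varprojlim X_n$. Then $M(Y)=\bigcup_nM(X_n)$, and homology commutes with direct limits. So $H_0(\Gamma,Y)\cong P/R\cong G$, and (2)--(4) hold.

A point of $Y$ with nontrivial stabilizer would lie over the orbit of some $p_n$, and its image in $X_n$ would contradict (i). So the action is free. It is minimal and locally contracting by (\ref{Notation}) and Lemma \ref{Lem:Comparison}. The last assertion follows from (\ref{Facts})(2) and (3).
\end{proof}

\section{Neutral spaces}

In this section we will construct the spaces to be placed at the vertices of a tree. Throughout, $\Lambda$ is a torsion-free group. Thus, a nonempty finite subset of a free $\Lambda$-set has trivial stabilizer.

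\begin{definition}
A nonempty compact $\Lambda$-space $Z$ is \emph{neutral} if $M(Z)=\Z1\oplus P$ for a free $\Z\Lambda$-submodule $P$.
\end{definition}

The standard example is the Bernoulli shift, where the monomials in the coordinates form an invariant basis (compare \cite{CEL}). We need examples which are amenable and free.

\begin{noname}\label{Products}
The tensor product over $\Z$ of a free $\Z\Lambda$-module and a $\Z$-free $\Z\Lambda$-module, with the diagonal action, is a free $\Z\Lambda$-module. So a countable product of neutral spaces $Z_i$ is neutral: its module is the direct sum of the modules $\bigotimes_{i\in F}P_i$, over all finite sets $F$ of indices.
\end{noname}

Let $C$ be a convex set, and let $(\ell_j)_{j\in I}$ be real affine functions on $C$. We call $a\in\{0,1\}^I$ \emph{compatible} with $\nu\in C$ if $\ell_j(\nu)\ge0$ whenever $a_j=1$, and $\ell_j(\nu)\le0$ whenever $a_j=0$. Let $Z_I(C)$ be the set of all $a$ which are compatible with some point of $C$. For a finite set $F\subseteq I$, put $x_F(a):=\prod_{j\in F}a_j$.

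The next lemma is a form of Lawrence's observation that convex sets give rise to lopsided sets \cite{Law}; see \cite{Mes} for monomial bases of such sets. We include the short proof.

\begin{lemma}\label{Lem:Lopsided}
Let $I$ be finite. The functions $x_F$, where $F$ runs over the subsets of $I$ such that the $\ell_j$, $j\in F$, have a common zero in $C$, form a basis of $\Z^{Z_I(C)}$.
\end{lemma}

\begin{proof}
We use induction on $|I|$, allowing $C$ to be empty. The case $I=\emptyset$ is trivial. Let $I=I'\sqcup\{j\}$ and $C_j:=\{\nu\in C\mid\ell_j(\nu)=0\}$. The projection $Z_I(C)\to Z_{I'}(C)$ is onto. The points of $C$ compatible with a given $a'\in Z_{I'}(C)$ form a convex set. Hence, $a'$ has two preimages if and only if $a'\in Z_{I'}(C_j)$. We get an exact sequence
$$0\longrightarrow\Z^{Z_{I'}(C)}\longrightarrow\Z^{Z_I(C)}\overset{\delta}{\longrightarrow}\Z^{Z_{I'}(C_j)}\longrightarrow0,$$
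where $\delta u(a'):=u(a',1)-u(a',0)$. For $F\subseteq I'$ we have $\delta x_{F\cup\{j\}}=x_F$. So the listed functions with $j\notin F$ form a basis of the kernel, and the remaining ones are mapped bijectively to a basis of the quotient.
\end{proof}

\begin{lemma}\label{Lem:NeutralAmenable}
If $\Lambda$ is exact, there is an amenable neutral $\Lambda$-space.
\end{lemma}

\begin{proof}
Let $\Lambda$ act amenably on a compact metrizable space $\Omega$, with maps $m_n$ as in (\ref{Facts})(2). The maps $\nu\mapsto\int m_n\,d\nu$ show that the action on the compact convex set $C:=\Prob(\Omega)$ is amenable.

Choose a dense sequence $(f_n)$ in $C(\Omega,\mathbb R)$. On the free $\Lambda$-set $J:=\Lambda\times\N$ define $\ell_{(\lambda,n)}(\nu):=\int f_n\,d(\lambda^{-1}\nu)$, so that $\ell_{\lambda j}(\lambda\nu)=\ell_j(\nu)$. The compatible pairs $(a,\nu)$ form a closed invariant subset of $\{0,1\}^J\times C$. Hence, $Z:=Z_J(C)$ is a compact $\Lambda$-space.

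If $\nu\ne\nu'$, then $\int f_n\,d\nu<0<\int f_n\,d\nu'$ for some $n$. So each $a\in Z$ is compatible with exactly one $\nu$. The resulting map $Z\to C$ is equivariant and has closed graph, so it is continuous. Thus, $Z$ is amenable.

The projection of $Z$ to $\{0,1\}^I$ is $Z_I(C)$ for every finite $I\subseteq J$. By Lemma \ref{Lem:Lopsided}, $M(Z)$ has a basis consisting of the $x_F$, where $F\subseteq J$ is finite and the $\ell_j$, $j\in F$, have a common zero. The group $\Lambda$ permutes this basis. It fixes $x_\emptyset=1$ and acts freely on the other elements.
\end{proof}

\begin{proposition}\label{Prop:Neutral}
Every exact torsion-free group $\Lambda$ has a neutral $\Lambda$-space on which it acts freely and amenably.
\end{proposition}

\begin{proof}
For $1\ne g\in\Lambda$, consider the coinduced Sturmian system
$$Z_g:=\{z\in S^\Lambda\mid z(g\lambda)=\tau(z(\lambda))\text{ for all }\lambda\},\qquad(\gamma z)(\lambda):=z(\lambda\gamma).$$
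Since $(gz)(1)=\tau(z(1))$, the element $g$ has no fixed points in $Z_g$. As a space, $Z_g$ is a product of copies of $S$, one for each coset $\langle g\rangle\lambda$. Put $\chi_\lambda(z):=\chi(z(\lambda))$. By (\ref{Sturmian}), $M(Z_g)$ has a basis consisting of the products $\prod_{\lambda\in F}\chi_\lambda$, where $F\subseteq\Lambda$ is finite and meets each coset at most once. Since $\gamma\chi_\lambda=\chi_{\lambda\gamma^{-1}}$, the space $Z_g$ is neutral.

The product of all the $Z_g$ and the space of Lemma \ref{Lem:NeutralAmenable} is free and amenable. It is neutral by (\ref{Products}).
\end{proof}

\section{Minimal actions of free products}

In this section we will produce admissible spaces to which Theorem \ref{Thm:Surgery} applies. Let $\Gamma=\Lambda_1*\Lambda_2$, where $\Lambda_1$ and $\Lambda_2$ are nontrivial, exact and torsion-free. The construction is of the kind used to describe boundaries of free products in terms of their factors \cite{MS}.

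\begin{noname}\label{Tree}
Let $T$ be the Bass--Serre tree of $\Gamma$. The group acts freely and transitively on its edges. There is an edge whose endpoints $v_1,v_2$ have stabilizers $\Lambda_1,\Lambda_2$. Let $\overline T$ be the set of vertices and ends of $T$. Each edge divides $\overline T$ into two \emph{half-trees}. These generate a compact, metrizable, totally disconnected topology in which the vertices are dense \cite[Section 5.2]{BO}.

Let $D_i$ be the half-tree determined by the edge $v_1v_2$ which does not contain $v_i$. Then
$$\overline T=D_1\sqcup D_2,\qquad\overline T\setminus\{v_i\}=\bigsqcup_{\lambda\in\Lambda_i}\lambda D_i.$$
Every neighborhood of $v_i$ contains all but finitely many of the sets $\lambda D_i$. Since $\Lambda_1$ and $\Lambda_2$ are infinite, there are no isolated points.
\end{noname}

\begin{lemma}\label{Lem:Tree}
The $\Gamma$-space $\overline T$ is minimal, and $M(\overline T)\cong\Z1\oplus\Z\Gamma$. Every end with nontrivial stabilizer is attracting, and there are infinitely many orbits of such ends.
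\end{lemma}

\begin{proof}
A nonempty open set contains a vertex, and hence a half-tree. A half-tree contains vertices of both types, and hence translates of both $D_1$ and $D_2$. Since $D_1\cup D_2=\overline T$, the action is minimal.

Orient the edges invariantly. Each $u\in M(\overline T)$ is a polynomial in indicator functions of half-trees, so its increments along the edges form a finitely supported function. This defines an equivariant map $M(\overline T)\to\Z\Gamma$ with kernel $\Z1$, which sends $1_{D_1}$ to a free generator.

The stabilizer of an end $\omega$ maps to $\Z$ by the signed translation length towards $\omega$. An element of the kernel fixes a ray, and hence is trivial. So a nontrivial stabilizer is generated by a hyperbolic element $g$ translating towards $\omega$. Take for $V$ the half-tree which contains $\omega$ and is determined by an edge on the axis of $g$. Then $gV\subsetneq V$ and $\bigcap_{n\ge0}g^nV=\{\omega\}$.

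Finally, fix $1\ne a\in\Lambda_1$ and $1\ne b\in\Lambda_2$. The elements $ab^k$, $k\ge1$, have the least possible positive translation length, namely $2$. So each of them generates the stabilizer of the end towards which it translates. They are pairwise nonconjugate, so these ends lie in different orbits.
\end{proof}

\begin{proposition}\label{Prop:Base}
Let $W$ be a $\Lambda_1$-space, possibly empty. There is a compact, amenable, admissible $\Gamma$-space $X$ such that
$$M(X)\cong\Z1\oplus P\oplus\big(\Z\Gamma\otimes_{\Z\Lambda_1}M(W)\big),$$
where $P$ is a free $\Z\Gamma$-module.
\end{proposition}

\begin{proof}
Let $Z_i$ be the $\Lambda_i$-space given by Proposition \ref{Prop:Neutral}. Let $W^+=W\cup\{\infty\}$ be the one-point compactification, so that $M(W^+)=\Z1\oplus M(W)$. Put $L_1:=Z_1\times W^+$ and $L_2:=Z_2$. The action of $\Lambda_i$ on $L_i$ is free and amenable. By (\ref{Products}), $M(L_i)=\Z1\oplus N_i$, where $N_2$ is a free module and $N_1$ is the direct sum of $M(W)$ and a free module.

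Since $D_i$ is a Cantor set, there is a continuous surjection $D_i\to L_i$. Extend it to a $\Lambda_i$-equivariant map $\phi_i:\overline T\setminus\{v_i\}\to L_i$. By (\ref{Tree}), this is a blow-up datum at $v_i$, with $V=\overline T$. Blow up the orbit of $v_1$. In the resulting space $v_2$ has a single preimage, at which $\phi_2$ pulls back to a blow-up datum. Blow up this orbit too, and let $\pi:X\to\overline T$ be the result.

At each of the two steps, the map $\hat\phi_i$ is defined on the whole space, and it is $\Lambda_i$-equivariant by density. So $f\mapsto\hat f$ is a $\Lambda_i$-equivariant map on $N_i\cong\overline M(L_i)$, and it induces a splitting of the sequence in Proposition \ref{Prop:BlowUp}. Therefore
$$M(X)\cong M(\overline T)\oplus(\Z\Gamma\otimes_{\Z\Lambda_1}N_1)\oplus(\Z\Gamma\otimes_{\Z\Lambda_2}N_2),$$
which has the required form by Lemma \ref{Lem:Tree}.

The extension $\pi$ is irreducible. Points over vertices have trivial stabilizer, and each end has a single preimage. So $X$ is admissible, by Lemma \ref{Lem:Tree}.

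There is a continuous $\Lambda_i$-equivariant map $X\to L_i$. Hence $\Lambda_i$, and so each of its conjugates, acts amenably on $X$. By (\ref{Facts})(6), $\Gamma$ acts amenably on $\overline T\times X$. The equivariant map $x\mapsto(\pi(x),x)$ then shows that $X$ is amenable.
\end{proof}

\begin{corollary}\label{Cor:Realize}
Let $W$ be a $\Lambda_1$-space, possibly empty, with $H_k(\Lambda_1,W)=0$ for $k\ne1$. Let $G$ be a countable abelian group, let $c\in G$, and let $0\le r\le\infty$. Then there is a free, minimal, amenable action of $\Gamma$ on a Cantor set $Y$ such that:
\begin{enumerate}
\item $C(Y)\rtimes\Gamma$ is a UCT Kirchberg algebra.
\item $(H_0(\Gamma,Y),[Y])\cong(G,c)$.
\item $H_1(\Gamma,Y)\cong H_1(\Gamma)\oplus H_1(\Lambda_1,W)\oplus\Z^{(r)}$.
\item The inclusion of the constants induces a bijection $H_k(\Gamma)\to H_k(\Gamma,Y)$ for $k\ge2$.
\end{enumerate}
\end{corollary}

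\begin{proof}
Take $X$ from Proposition \ref{Prop:Base}. By Shapiro's lemma, $H_0(\Gamma,X)$ is free abelian with $[X]$ as part of a basis, and $H_k(\Gamma,X)=H_k(\Gamma)\oplus H_k(\Lambda_1,W)$ for $k\ge1$. Apply Theorem \ref{Thm:Surgery} to any homomorphism $\mu$ with $\mu([X])=c$.
\end{proof}

\section{Crossed products by free groups}

In this section we will determine the Kirchberg algebras represented by each free group. We first need a noncompact admissible space. We use the enveloping action of the usual partial action describing $\Oo_2$.

\begin{lemma}\label{Lem:Cuntz}
There is a noncompact, amenable, admissible $\F_2$-space all of whose homology groups vanish.
\end{lemma}

\begin{proof}
Let $a,b$ be free generators, and let $V:=\{a,b\}^\N\subseteq\partial\F_2$ be the set of positive infinite words. If $\gamma$ has reduced form $uv^{-1}$, with $u,v$ positive or empty words, then $V\cap\gamma V=uV$. Otherwise $V\cap\gamma V=\emptyset$. So we may topologize $X:=\bigcup_\gamma\gamma V$ by declaring each $\gamma V$, with its usual topology, to be open. The inclusion $X\to\partial\F_2$ is continuous, so $X$ is Hausdorff and amenable. Every nonempty open set contains a translate of $V$, so $X$ is minimal.

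A point with nontrivial stabilizer is eventually periodic. So its orbit contains a point $www\cdots$, where $w$ is a positive word which is not a proper power. This point has stabilizer $\langle w\rangle$ and is attracting, with $g=w$. The words $w=ab^k$ give different orbits. Hence, $X$ is admissible.

Let $U_\gamma$ be the canonical unitaries. The projection $1_V$ is full in $C_0(X)\rtimes\F_2$, and its corner is generated by the isometries $U_a1_V$ and $U_b1_V$, whose range projections add up to $1_V$. So this corner is $\Oo_2$, which has trivial $K$-theory. By (\ref{Facts})(5), $H_0$ and $H_1$ vanish. The higher groups vanish because $\F_2$ is free. Finally, $X$ is not compact, since otherwise the constants would give nonzero elements of
$H_1(\F_2,X)=\{(f,f')\in M(X)^2\mid(1-a)f+(1-b)f'=0\}$.
\end{proof}

Theorem \ref{Thm:Surgery} now gives the following.

\begin{corollary}\label{Cor:F2}
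Let $G$ be a countable abelian group, and let $0\le r\le\infty$. There is a noncompact, free, minimal, amenable $\F_2$-space $Y$ without isolated points such that $H_0(\F_2,Y)\cong G$, $H_1(\F_2,Y)\cong\Z^{(r)}$, and $C_0(Y)\rtimes\F_2$ is a UCT Kirchberg algebra.
\end{corollary}

\begin{theorem}\label{Thm:FreeGroups}
Let $2\le n\le\infty$, and let $A$ be a UCT Kirchberg algebra.
\begin{enumerate}
\item If $A$ is unital, then $\F_n$ represents $A$ if and only if $K_1(A)$ is free abelian of rank at least $n$.
\item If $A$ is not unital, then $\F_n$ represents $A$ if and only if $K_1(A)$ is free abelian.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $X$ be any $\F_n$-space, and let $g_1,g_2,\dots$ be free generators. By (\ref{Facts})(5), $K_1(C_0(X)\rtimes_r\F_n)$ is the kernel of
$$\bigoplus_iM(X)\to M(X),\qquad(f_i)\mapsto\sum_i(f_i-g_if_i).$$
This is a subgroup of a free abelian group. If $X$ is compact, it contains the copy of $\Z^{(n)}$ formed by the constants. So the conditions are necessary.

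For sufficiency in (1), write $\F_n=\Z*\F_{n-1}$ and $K_1(A)\cong\Z^{(n)}\oplus\Z^{(r)}$. Apply Corollary \ref{Cor:Realize} with $W=\emptyset$ and $(G,c)=(K_0(A),[1])$. By (\ref{Facts})(5) and (1), the crossed product is isomorphic to $A$.

In (2), the same two facts and Corollary \ref{Cor:F2} show that $\F_2$ represents $A$. Since $A$ is stable, so does $\F_n$, by (\ref{Facts})(4).
\end{proof}

Free groups cannot produce torsion in $H_1$, but a product of two of them can.

\begin{lemma}\label{Lem:Moore}
Let $\Lambda$ be a group containing $\F_2\times\F_2$, and let $G$ be a countable abelian group. There is a $\Lambda$-space $W$ with $H_1(\Lambda,W)\cong G$ and $H_k(\Lambda,W)=0$ for $k\ne1$.
\end{lemma}

\begin{proof}
By Corollary \ref{Cor:F2}, there are $\F_2$-spaces $W'$ and $W''$ whose homology is $G$ concentrated in degree $0$, and $\Z$ concentrated in degree $1$, respectively. We have $M(W'\times W'')=M(W')\otimes M(W'')$, and both factors are free abelian groups. By the K\"unneth formula, the homology of the $(\F_2\times\F_2)$-space $W'\times W''$ is $G$, concentrated in degree $1$. Now induce this space to $\Lambda$.
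\end{proof}

\section{Representing all Kirchberg algebras}

In this section we will pass from homology to $K$-theory and prove the main theorem.

\begin{definition}
A group $\Gamma$ is \emph{$K$-acyclic} if the map $K_*(\mathrm{pt})\to K_*(B\Gamma)$ is bijective.
\end{definition}

Acyclic groups, that is, groups with $H_k(\Gamma)=0$ for all $k\ge1$, are $K$-acyclic. The classifying space of a free product is a wedge, so a free product is $K$-acyclic if and only if both factors are.

\begin{lemma}\label{Lem:KTheory}
Let $\Gamma$ be torsion-free and $K$-acyclic. Then $H_1(\Gamma)=0$. If $Y$ is a compact amenable $\Gamma$-space such that $H_k(\Gamma)\to H_k(\Gamma,Y)$ is bijective for all $k\ge2$, then
$$\big(K_0(C(Y)\rtimes\Gamma),[1],K_1(C(Y)\rtimes\Gamma)\big)\cong\big(H_0(\Gamma,Y),[Y],H_1(\Gamma,Y)\big).$$
\end{lemma}

\begin{proof}
Consider the spectral sequences (\ref{Spectral}) for $\C$ and for $C(Y)$. Both vanish for odd $q$.

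We claim that, in the first one, no nonzero differential ends in the columns $p=0,1$. For $p=0$ this holds because a point is a retract of $B\Gamma$. For $p=1$, notice that the reduced homology of $\Q/\Z$ is concentrated in odd degrees, so the spectral sequence of $B(\Q/\Z)$ has no nonzero differentials. Homomorphisms $\Gamma\to\Q/\Z$ separate the elements of $H_1(\Gamma)$, and the claim follows by naturality. Since $\Gamma$ is $K$-acyclic, $E^\infty_{p,q}(\C)=0$ for $p\ge1$. In particular, $H_1(\Gamma)=0$.

The map $E^s_{p,q}(\C)\to E^s_{p,q}(C(Y))$ is bijective for $p\ge2$ when $s=2$. Suppose that this holds for some $s\ge2$. A differential $d^s$ ending in column $0$ or $1$ starts in a column $p\ge2$, so by the claim it vanishes for $C(Y)$ as well. The other differentials correspond under the bijections. Hence, the statement holds for $s+1$.

We conclude that $E^\infty_{p,q}(C(Y))$ vanishes for $p\ge2$ and equals $E^2_{p,q}(C(Y))$ for $p=0,1$. The result follows from (\ref{Spectral}).
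\end{proof}

The next result explains our hypotheses on the group. A similar restriction for the Jiang--Su algebra is due to Ma and Wu; see \cite[Section 1.2]{CHS}.

\begin{proposition}\label{Prop:Necessary}
If a group $\Gamma$ represents $\Oo_\infty$, then $\Gamma$ is exact, torsion-free and $K$-acyclic.
\end{proposition}

\begin{proof}
Let $\Oo_\infty\cong C(X)\rtimes\Gamma$ as in Definition \ref{Def:Represents}. The action is amenable, so $\Gamma$ is exact. Let $g\in\Gamma$ have finite order $m$. Since $\langle g\rangle$ acts freely on the Cantor set $X$, it has a clopen fundamental domain $U$, and so $[1]=m[1_U]$ in $K_0$. As $[1]$ generates $K_0(\Oo_\infty)\cong\Z$, we get $m=1$.

By the UCT, there is an element of $KK(C(X)\rtimes\Gamma,\C)$ sending $[1]$ to $1$. Since $\Gamma$ is discrete, this group is $KK^\Gamma(C(X),\C)$ \cite[Theorem 20.2.7]{Black}. Composing with the inclusion $\C\to C(X)$, we get an element of $KK^\Gamma(\C,\C)$ which acts as the identity on $K_*(\C)$. By (\ref{Spectral}), it induces an automorphism of $K_*(B\Gamma)$. This automorphism factors through $\Ktop_*(\Gamma;C(X))\cong K_*(\Oo_\infty)$. So $K_1(B\Gamma)=0$, and $K_0(B\Gamma)$ is a direct summand of $\Z$. The latter group contains $K_0(\mathrm{pt})$ as a direct summand, so the two are equal.
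\end{proof}

We can now prove the main result of the paper.

\begin{theorem}\label{Thm:Main}
Let $\Gamma$ be a free product of two nontrivial countable groups. The following are equivalent:
\begin{enumerate}
\item $\Gamma$ is exact, torsion-free and $K$-acyclic.
\item $\Gamma$ represents every UCT Kirchberg algebra whose $K_1$-group is free abelian.
\item $\Gamma$ represents $\Oo_\infty$.
\end{enumerate}
If $\Gamma$ contains $\F_2\times\F_2$, they are also equivalent to:
\begin{enumerate}
\item[(4)] $\Gamma$ represents every UCT Kirchberg algebra.
\end{enumerate}
\end{theorem}

\begin{proof}
Clearly $(4)\Rightarrow(2)\Rightarrow(3)$, and $(3)\Rightarrow(1)$ is Proposition \ref{Prop:Necessary}.

Assume (1), and write $\Gamma=\Lambda_1*\Lambda_2$. Both factors satisfy (1). The group $\F_2\times\F_2$ is neither cyclic nor a nontrivial free product. So, if $\Gamma$ contains it, Kurosh's theorem allows us to assume that $\Lambda_1$ contains it. Let $A$ be a UCT Kirchberg algebra, and suppose that $K_1(A)$ is free or that $\Lambda_1$ contains $\F_2\times\F_2$. We show that $\Gamma$ represents $A$.\vspace{.1truecm}

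First, let $A$ be unital. If $K_1(A)\cong\Z^{(r)}$, take $W=\emptyset$. Otherwise take $r=0$, and let $W$ be the $\Lambda_1$-space given by Lemma \ref{Lem:Moore} for the group $K_1(A)$. Apply Corollary \ref{Cor:Realize} with $(G,c)=(K_0(A),[1])$. We get a free, minimal, amenable action on a Cantor set $Y$ whose crossed product is a unital UCT Kirchberg algebra. By Lemma \ref{Lem:KTheory}, its invariant is $(K_0(A),[1],K_1(A))$. So $C(Y)\rtimes\Gamma\cong A$, by (\ref{Facts})(1).

Next, let $A$ be nonunital. Then $A\cong A_0\otimes\mathcal K$, where $A_0$ is a nonzero unital corner of $A$. Choose $1\ne b\in\Lambda_2$, and let $\Gamma_0$ be the subgroup generated by $\Lambda_1$ and $b\Lambda_1b^{-1}$. It is isomorphic to $\Lambda_1*\Lambda_1$, so it represents $A_0$ by the unital case. It lies in the kernel of the retraction $\Gamma\to\Lambda_2$, so it has infinite index. By (\ref{Facts})(4), $\Gamma$ represents $A$.
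\end{proof}

To make this explicit, consider Higman's group \cite{Hig}
$$\mathsf H:=\langle a_i\ (i\in\Z/4)\mid a_i^{-1}a_{i+1}a_i=a_{i+1}^2\rangle.$$
It is an amalgam of two groups over $\F_2$, each of which is an amalgam of two copies of the solvable group $BS(1,2)$ over $\Z$. So $\mathsf H$ is torsion-free, exact, and contains $\F_2$. It is acyclic by \cite{DV}. Hence, $\mathsf H\times\mathsf H$ is exact, torsion-free and acyclic, and contains $\F_2\times\F_2$. Theorem \ref{Thm:Main} gives the following.

\begin{corollary}\label{Cor:Higman}
Let $\Gamma$ be the finitely presented group $(\mathsf H\times\mathsf H)*\mathsf H$. Every UCT Kirchberg algebra $A$ is isomorphic to $C_0(X)\rtimes\Gamma$ for a free, minimal, amenable action of $\Gamma$ on $X$, where $X$ is the Cantor set if $A$ is unital, and the Cantor set minus a point otherwise.
\end{corollary}

The transformation groupoid of a free action is principal, and so its unit space gives a $C^*$-diagonal in the sense of Kumjian \cite{Kum}. Thus, we obtain a zero-dimensional version of the main theorems of \cite{ES3,OY} on Kirchberg algebras.

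\begin{corollary}
Every UCT Kirchberg algebra is the $C^*$-algebra of a second countable, Hausdorff, minimal, amenable, principal ample groupoid. In particular, every unital one has a $C^*$-diagonal with Cantor spectrum.
\end{corollary}

\begin{remark}
We do not obtain a description of all the groups which represent every UCT Kirchberg algebra. Proposition \ref{Prop:Necessary} holds for arbitrary groups, but our proof of its converse needs a free product decomposition. The subgroup $\F_2\times\F_2$ enters only through Lemma \ref{Lem:Moore}, and we do not know whether this hypothesis can be removed from Theorem \ref{Thm:Main}.
\end{remark}

\begin{thebibliography}{99}

\bibitem{AS} J. Aakre, N. Szak\'acs, \emph{On the simplicity of Katsura algebras}, arXiv:2607.07227.

\bibitem{AD1} C. Anantharaman-Delaroche, \emph{Purely infinite $C^*$-algebras arising from dynamical systems}, Bull. Soc. Math. France 125 (1997), 199--225.

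\bibitem{AD2} C. Anantharaman-Delaroche, \emph{Amenability and exactness for dynamical systems and their $C^*$-algebras}, Trans. Amer. Math. Soc. 354 (2002), 4153--4178.

\bibitem{ArS} R. J. Archbold, J. S. Spielberg, \emph{Topologically free actions and ideals in discrete $C^*$-dynamical systems}, Proc. Edinburgh Math. Soc. 37 (1994), 119--124.

\bibitem{Black} B. Blackadar, \emph{$K$-theory for operator algebras}, 2nd ed., Cambridge Univ. Press, 1998.

\bibitem{BCSS} J. H. Brown, L. O. Clark, A. Sierakowski, A. Sims, \emph{Purely infinite simple $C^*$-algebras that are principal groupoid $C^*$-algebras}, arXiv:1504.04794.

\bibitem{BO} N. P. Brown, N. Ozawa, \emph{$C^*$-algebras and finite-dimensional approximations}, Amer. Math. Soc., 2008.

\bibitem{BK} A. Buss, J. Kranz, \emph{On groupoids beyond partial actions, inner amenability, and models for Kirchberg algebras}, arXiv:2604.17921.

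\bibitem{CEO} J. Chabert, S. Echterhoff, H. Oyono-Oyono, \emph{Shapiro's lemma for topological $K$-theory of groups}, Comment. Math. Helv. 78 (2003), 203--225.

\bibitem{CFH} L. O. Clark, J. Fletcher, A. an Huef, \emph{All classifiable Kirchberg algebras are $C^*$-algebras of ample groupoids}, arXiv:1904.07431.

\bibitem{CEL} J. Cuntz, S. Echterhoff, X. Li, \emph{On the $K$-theory of crossed products by automorphic semigroup actions}, Q. J. Math. 64 (2013), 747--784.

\bibitem{CHS} J. Curda, S. Hua, R. Slutsky, \emph{$C^*$-algebras constructed using acyclic groups}, arXiv:2611.21817.

\bibitem{DV} E. Dyer, A. T. Vasquez, \emph{Some small aspherical spaces}, J. Austral. Math. Soc. 16 (1973), 332--352.

\bibitem{ElS} G. A. Elliott, A. Sierakowski, \emph{$K$-theory of certain purely infinite crossed products}, arXiv:1110.6614.

\bibitem{ES1} S. Evington, P. Sibbel, \emph{$C^*$-diagonals with Cantor spectrum in Cuntz algebras}, arXiv:2506.22163.

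\bibitem{ES2} S. Evington, P. Sibbel, \emph{Principal groupoid models for stable UCT Kirchberg algebras}, arXiv:2605.30147.

\bibitem{ES3} S. Evington, P. Sibbel, \emph{Every classifiable simple $C^*$-algebra has a $C^*$-diagonal}, arXiv:2611.04648.

\bibitem{EP} R. Exel, E. Pardo, \emph{Representing Kirchberg algebras as inverse semigroup crossed products}, arXiv preprint, March 2013.

\bibitem{Hig} G. Higman, \emph{A finitely generated infinite simple group}, J. London Math. Soc. 26 (1951), 61--64.

\bibitem{Kas} G. G. Kasparov, \emph{Equivariant $KK$-theory and the Novikov conjecture}, Invent. Math. 91 (1988), 147--201.

\bibitem{Kat} T. Katsura, \emph{A class of $C^*$-algebras generalizing both graph algebras and homeomorphism $C^*$-algebras IV, pure infiniteness}, J. Funct. Anal. 254 (2008), 1161--1187.

\bibitem{Kum} A. Kumjian, \emph{On $C^*$-diagonals}, Canad. J. Math. 38 (1986), 969--1008.

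\bibitem{Law} J. Lawrence, \emph{Lopsided sets and orthant-intersection by convex sets}, Pacific J. Math. 104 (1983), 155--173.

\bibitem{MS} A. Martin, J. \'Swi\k{a}tkowski, \emph{Infinitely-ended hyperbolic groups with homeomorphic Gromov boundaries}, J. Group Theory 18 (2015), 273--289.

\bibitem{Mes} T. M\'esz\'aros, \emph{Standard monomials and extremal point sets}, arXiv:1908.03045.

\bibitem{OY} D. Oyetunbi, D. Yang, \emph{A principal groupoid model for Kirchberg algebras}, arXiv:2612.15759.

\bibitem{Phil} N. C. Phillips, \emph{A classification theorem for nuclear purely infinite simple $C^*$-algebras}, Doc. Math. 5 (2000), 49--114.

\bibitem{PV} M. Pimsner, D. Voiculescu, \emph{$K$-groups of reduced crossed products by free groups}, J. Operator Theory 8 (1982), 131--156.

\bibitem{PY} V. Proietti, M. Yamashita, \emph{Homology and $K$-theory of dynamical systems I. Torsion-free ample groupoids}, Ergodic Theory Dynam. Systems 42 (2022), 2630--2660.

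\bibitem{Ror} M. R\o rdam, \emph{Classification of nuclear, simple $C^*$-algebras}, Encyclopaedia Math. Sci. 126, Springer, 2002.

\bibitem{RS} M. R\o rdam, A. Sierakowski, \emph{Purely infinite $C^*$-algebras arising from crossed products}, arXiv:1006.1304.

\bibitem{STW} C. Schafhauser, A. Tikuisis, S. White, \emph{Nuclear $C^*$-algebras: 99 problems}, preprint, 2025.

\bibitem{SW} P. Sibbel, W. Winter, \emph{A Cantor spectrum diagonal in $\Oo_2$}, preprint, 2024.

\bibitem{Sp} J. Spielberg, \emph{Graph-based models for Kirchberg algebras}, J. Operator Theory 57 (2007), 347--374.

\bibitem{Suz} Y. Suzuki, \emph{Amenable minimal Cantor systems of free groups arising from diagonal actions}, arXiv:1312.7098.

\bibitem{Tu} J.-L. Tu, \emph{La conjecture de Baum--Connes pour les feuilletages moyennables}, $K$-Theory 17 (1999), 215--264.

\bibitem{Wu} V. Wu, \emph{$C^*$-algebras associated to directed graphs of groups, and models of Kirchberg algebras}, arXiv:2403.02849.

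\end{thebibliography}

\end{document}
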